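\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\cH{\mathcal{H}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\bH{\mathbf{H}}
\def\la{\lambda}
\def\al{\alpha}
\def\ls{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Low regularity well-posedness and ill-posedness\\ of compressible Euler equations in a physical vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many derivatives are needed to solve the three-dimensional compressible Euler equations for a polytropic gas with a physical vacuum boundary. Let $\al=1/(\gamma-1)$. Jang and Masmoudi constructed solutions from $2[\al]+9$ weighted derivatives, and Ifrim and Tataru lowered the requirement to $s>\al+5$. Using the dispersion of sound along the boundary, we prove local well-posedness for $s>\al+19/4$ when the initial vorticity is H\"older continuous. This condition is implied by the hypotheses of both earlier theorems. We then show that it cannot be dropped: for unrestricted vorticity the problem is ill-posed when $\al+4<s\le\al+5$, endpoint included, near every smooth datum.
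\end{abstract}

\section{Introduction}

The density $\rho$ and the velocity $u$ of an isentropic polytropic gas obey
\begin{equation}\label{EE}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=0,\qquad p=K\rho^\gamma,
\end{equation}
where $K>0$ and $\gamma>1$. We consider a gas that fills a bounded moving region $\Omega_t\subset\R^3$ and is surrounded by vacuum. The boundary is called a \emph{physical vacuum} if the sound speed $c=\sqrt{p'(\rho)}$ satisfies
\[
c^2\sim \operatorname{dist}(x,\partial\Omega_t).
\]
The boundary then has a finite, nonzero acceleration, and the density vanishes like the distance to the power $\al=1/(\gamma-1)$.

Since the system degenerates on $\partial\Omega_t$, it has to be studied in weighted spaces. Local solutions were constructed in one dimension in \cite{JM09,CS11}. In three dimensions, after the a priori estimates of \cite{CLS}, they were constructed by Coutand and Shkoller \cite{CS12} and by Jang and Masmoudi \cite{JM}. The theorem of \cite{JM} covers all $\gamma>1$ and requires $N\ge 2[\al]+9$ weighted derivatives. Ifrim and Tataru \cite{IT} later proved Hadamard well-posedness in a scale of weighted spaces $\bH^s$ for $s>\al+5$. This is one derivative above the scaling exponent $\al+4$, and it is the range in which Sobolev embedding makes $u$ Lipschitz. The same threshold appears in the non-isentropic theory of Liu and Luo \cite{LL}. To our knowledge it has not been lowered, even for irrotational flows, nor shown to be necessary.

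The purpose of this article is to address both points. We prove well-posedness for $s>\al+19/4$ if the initial vorticity is H\"older continuous, and we prove that $s>\al+5$ is optimal if nothing is assumed about the vorticity.

\subsection{Low regularity theories of Euler flows}

Away from vacuum, Strichartz estimates make it possible to solve quasilinear wave equations below the range of the energy method. The first such results, due to Bahouri and Chemin \cite{BC} and Tataru \cite{Ta}, use dispersion on short time intervals whose length depends on the frequency. Koch and Tzvetkov \cite{KT} gave a particularly simple form of this idea, and the sharp result is due to Smith and Tataru \cite{ST}. For compressible flows with vorticity, gains of this kind were obtained under additional assumptions on the vorticity in \cite{DLMS,Wa}.

For the physical vacuum, the closest work is that of Avadanei \cite{A1,A2}. He studied the linearized irrotational equation, proved Strichartz estimates on the half-space and on an affine background, and built counterexamples from gallery modes. He also asked whether such estimates can lower the threshold of \cite{IT}. Our treatment of the half-space uses the same modes.

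In the opposite direction, Bourgain and Li \cite{BL} proved that the incompressible Euler equations are ill-posed at the Lipschitz threshold, by creating a large Lagrangian deformation and using it to amplify a small perturbation. We follow this plan. The amplification is computed with the short-wave system of \cite{FV,LH}, and the deformation is produced by shear at the vacuum boundary.

\section{Formulation and Main Results}\label{sec:main}

\subsection{The system in terms of the enthalpy}

Let $\kappa=\gamma-1=1/\al$, let $r=\frac{K\gamma}{\gamma-1}\rho^{\gamma-1}$, and let $D_t=\partial_t+u\cdot\nabla$. Then \eqref{EE} becomes
\begin{equation}\label{E}
D_tr+\kappa r\dv u=0,\qquad D_tu+\nabla r=0\qquad\text{in }\Omega_t=\{r(t)>0\}.
\end{equation}
If $X$ is the flow map of $u$, $J=\det DX$ and $\omega=\curl u$, then
\begin{equation}\label{transport}
r(t,X)=r_0J^{-\kappa},\qquad D_t\omega=\omega\cdot\nabla u-\omega\dv u .
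\end{equation}

A \emph{state} is a pair $U=(r,u)$ on a bounded $C^1$ domain $\Omega$, with $r\in C^1(\overline\Omega)$, $r>0$ in $\Omega$, and $r=0$, $\nabla r\ne0$ on $\partial\Omega$. It is \emph{smooth} if $r,u\in C^\infty(\overline\Omega)$. A \emph{solution} is a family of states such that $\partial\Omega_t$ varies continuously, $r$, $\nabla r$ and $u$ are continuous up to the boundary, and \eqref{E} holds classically inside.

\subsection{Notation}

To control the geometry, we fix $r_*\in C^1(\R^3)$, equal to $-1$ outside a ball, with $\nabla r_*\ne0$ on $\{r_*=0\}$. A state is \emph{$\delta'$-close} if $\{r_*>\delta'\}\subset\Omega$ and $\|r-r_*\|_{C^1(\Omega)}\le\delta'$. We fix $\delta_0$ so small that the boundaries of all $4\delta_0$-close states are graphs with small Lipschitz constant in one finite set of charts. For such states $r\sim d$, where $d$ is the distance to $\partial\Omega$. Every state is $\delta_0$-close to a suitable $r_*$, namely an extension of $r$. All constants may depend on $\al$ and $r_*$.

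For a pair $V=(q,w)$ and an integer $N\ge0$ we set
\[
|V|_N=\|d^{\frac{\al-1+N}2}\nabla^Nq\|_{L^2(\Omega)}+\|d^{\frac{\al+N}2}\nabla^Nw\|_{L^2(\Omega)},\qquad \|V\|_N=|V|_0+|V|_N .
\]
Fix an even integer $N_0\ge4\al+20$. For real $0<s<N_0$, the space $\cH^s$ is obtained by interpolation between $N=0$ and $N=N_0$. Thus $\|V\|_s^2$ is the infimum of $\sum_k a_k^2$ over all decompositions
\begin{equation}\label{dec}
V=\sum_{k\ge0}V_k,\qquad 2^{ks}|V_k|_0+2^{k(s-N_0)}\|V_k\|_{N_0}\le a_k .
\end{equation}
These are the spaces of \cite{IT}, where $s$ is written $2k$. The set of states in $\cH^s$ is denoted by $\bH^s$. We say that $U_i\to U$ in $\bH^s$ if $\partial\Omega_i\to\partial\Omega$ and there are pairs $V$, smooth near $\overline\Omega$, that make
$\|U-V\|_{\cH^s(\Omega)}+\limsup_i\|U_i-V\|_{\cH^s(\Omega_i)}$ arbitrarily small. Throughout,
\[
\sigma=s-\al-4,\qquad A(U)=\|r\|_{C^{1,1/4}}+\|u\|_{C^{3/4}},\qquad B(U)=\|r\|_{C^{1,1/2}}+\|u\|_{C^1}.
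\]

\subsection{Main results}

\begin{theorem}\label{thm1}
Let $\al>0$, $\al+\frac{19}4<s\le\al+5$, $0<\theta<\frac18(s-\al-\frac{19}4)$ and $M>0$. There are $T>0$ and $C$ such that every $\delta_0$-close state $U_0=(r_0,u_0)$ with
\begin{equation}\label{data}
\|U_0\|_s+\|\curl u_0\|_{C^\theta(\Omega_0)}\le M
\end{equation}
is the initial value of a solution $U\in C([0,T];\bH^s)$ of \eqref{E} satisfying
\[
\sup_{[0,T]}\big(\|U\|_s+\|\curl u\|_{C^\theta}\big)\le C,\qquad \int_0^T\big(\|r\|_{C^{1,1/2}}+\|u\|_{C^{1,\theta}}\big)\,dt\le1 .
\]
It is the only solution with $A\in L^\infty_t$ and $B\in L^1_t$. On the set of such data, the map $(t,U_0)\mapsto U(t)$ is continuous for the topology of $\bH^s$.
\end{theorem}

Any H\"older exponent of the vorticity will do, since it can be decreased. In particular the theorem applies to all irrotational data in $\bH^s$. If $s>\al+5$, then $\nabla u_0$ is H\"older continuous by Lemma \ref{emb} below. Hence Theorem \ref{thm1} covers all the three-dimensional data of \cite{IT}, and also data whose velocity is not Lipschitz.

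\begin{remark}
Suppose that the hypotheses of \cite{JM} hold with an integer $N>\al+19/4$. Then $U_0\in\bH^s$ for $s<N$. The curl part of the energy of \cite{JM} gives $d^{(1+\al+N)/2}\nabla^N\curl u_0\in L^2$. By Hardy's inequality $\curl u_0\in H^{(N-1-\al)/2}$, so it is H\"older continuous. Thus $N\ge2[\al]+9$ can be replaced by $N>\al+19/4$ with no new assumption, the solution being measured in $\bH^s$.
\end{remark}

The second theorem shows that the condition on the vorticity cannot be removed.

\begin{theorem}\label{thm2}
Let $\al>0$ and $\al+4<s\le\al+5$. Let $(r_0,u_0)$ be any smooth state and let $\varepsilon,T,M>0$. There is $w_0\in C^\infty(\overline\Omega_0)$ with $\|(0,w_0)\|_s\le\varepsilon$ such that \eqref{E} has no solution on $[0,T]$ with initial value $(r_0,u_0+w_0)$ and $\sup_{[0,T]}\|U(t)\|_s\le M$.
\end{theorem}

Together with \cite{IT}, this settles the whole subcritical range $s>\al+4$: the problem is locally well-posed in $\bH^s$ if and only if $s>\al+5$.

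We use the following known results.

\begin{proposition}[{\cite[Theorems 1--4]{IT}; see also \cite[\S1.4]{LL}}]\label{IT}\leavevmode
\begin{enumerate}
\item[(i)] Every smooth state is the initial value of a smooth solution on some time interval.
\item[(ii)] If a smooth solution on $[0,T)$ is $4\delta_0$-close and $A\le M_1$, then for every even $N$
\[
\|U(t)\|_N\le C\exp\Big(C\int_0^tB\,dt'\Big)\|U(0)\|_N,\qquad C=C(N,M_1).
\]
If moreover $B\in L^1(0,T)$, the solution extends smoothly beyond $T$.
\item[(iii)] Two solutions with the same initial value, $A\in L^\infty_t$ and $B\in L^1_t$ coincide.
\end{enumerate}
\end{proposition}

Our $B$ dominates the control parameter of \cite{IT}. The bound on $A$ makes their scale-invariant parameter small on balls of a fixed size, as their estimates require. For uniqueness with $B\in L^1_t$, see the comment after their Theorem 1.

The proof of Theorem \ref{thm1} starts, as in \cite{IT}, from the smooth solutions obtained by regularizing the data at the frequencies $\la=2^j$. The task is to bound $B$ in $L^1_t$. The difference of two consecutive solutions is a wave of frequency $\la$. On time intervals of length $\la^{-1/2}$, and in Lagrangian coordinates, it solves a fixed model system on the half-space with acceptable errors. The model gains half a derivative, and summing over the intervals costs one quarter. This controls the enthalpy. The velocity is then recovered from the enthalpy and the vorticity by a degenerate Schauder estimate.

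Section \ref{sec:spaces} contains the weighted inequalities. The a priori estimates are proved in Section \ref{sec:apriori}, Theorem \ref{thm1} in Section \ref{sec:exist}, and Theorem \ref{thm2} in Section \ref{sec:ill}. Section \ref{sec:disc} describes what remains open.

\section{Weighted Sobolev spaces}\label{sec:spaces}

\subsection{Embeddings}

Given $\la\ge1$, put
\[
m=d+\la^{-2},\qquad \ell=\la^{-1}m^{1/2},\qquad n=\la m^{1/2}\ge1 .
\]
Thus $\ell=n\la^{-2}$ is the local wavelength of sound of frequency $\la$, and $m=n\ell$. Let $f^*(x)$ be the supremum of $|f|$ over the points of the domain within $\ell(x)$ of $x$, and define
\[
[V]_k=\|m^{\frac{\al-1}2}\ell^k(\nabla^kq)^*\|_{L^2}+\|m^{\frac\al2}\ell^k(\nabla^kw)^*\|_{L^2}.
\]
We use the same notation on neighborhoods of $\Omega$ of width at most $\la^{-2}$, with $d=0$ outside $\Omega$. Moving the boundary by $O(\la^{-2})$ changes $m$ only by a bounded factor.

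\begin{lemma}\label{emb}
Let $0\le i\le k$ and $N>2k+\al+3$. Then
\begin{equation}\label{emb1}
[V]_k\ls\la^{-i}|V|_i+\la^{-N}|V|_N ,
\end{equation}
and the integrals in $|V|_i$ may be restricted to $\{d>c\la^{-2}\}$. Moreover $|V|_k\ls\la^k[V]_k$, and
\begin{equation}\label{emb2}
\ell^k|\nabla^kq|\ls\la^{\al+2}n^{-\al-\frac12}[V]_k,\qquad \ell^k|\nabla^kw|\ls\la^{\al+3}n^{-\al-\frac32}[V]_k .
\end{equation}
\end{lemma}

\begin{proof}
Each $x\in\Omega$ is the vertex of a cone in $\Omega$ of height $\sim\ell$ on which $d(x')\gtrsim m|x'-x|/\ell$. The cone contains a ball of radius $\sim\ell$ on which $d\sim m$. Sobolev's integral representation gives
\[
\ell^k|\nabla^kf(x)|\ls\ell^{-3}\int_{\rm ball}|f|+\ell^k\int_{\rm cone}|x'-x|^{N-k-3}|\nabla^Nf|\,dx'.
\]
If $N>2k+a+3$, the Cauchy--Schwarz inequality bounds this by
\[
\ell^{-3/2}m^{-a/2}\big(\|d^{a/2}f\|_{L^2({\rm ball})}+\la^{-N}\|d^{(a+N)/2}\nabla^Nf\|_{L^2({\rm cone})}\big).
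\]
We square and integrate in $x$. With $a=\al-1$ and $a=\al$ this proves \eqref{emb1} for $i=0$. For general $i$, apply it to $\nabla^if$ with $a+i$ in place of $a$. The bound on $|V|_k$ holds because, for $a>-1$, the average of $d^a$ at scale $\ell$ is $O(m^a)$. Finally, $|f(x)|\le f^*(x')$ on a set of measure $\sim\ell^3$, which gives \eqref{emb2}.
\end{proof}

Applying the lemma with $\la=2^k$ to the pieces in \eqref{dec}, we get for $i\le2$
\begin{equation}\label{pieces}
|\nabla^iq_k|\ls2^{k(2i-2-\sigma)}a_k,\qquad |\nabla^iw_k|\ls2^{k(2i-1-\sigma)}a_k,\qquad d|\nabla w_k|\ls2^{-k(1+\sigma)}a_k .
\end{equation}
So for $\sigma>0$ the norm $\|U\|_s$ controls $u$, $d\nabla u$ and a H\"older norm of $\nabla r$. For $\sigma>1/2$ it controls $A$, and for $\sigma>1$ it controls a H\"older norm of $\nabla u$.

We also use the elementary inequality, valid for $k<k'$ and $\varrho\le\ell(x)$,
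\begin{equation}\label{landau}
\varrho^k|\nabla^kf(x)|\ls\sup|f|+\varrho^{k'}\sup|\nabla^{k'}f| ,
\end{equation}
where the suprema are over the points of $\Omega$ within $\varrho$ of $x$.

\subsection{Regularization of the data}

We need a regularization that does not destroy the bound on the vorticity. Below $\la=2^j$, and $\Omega^{(j)}$ is the $\la^{-2}$-neighborhood of $\Omega_0$.

\begin{lemma}\label{reg}
Let $U_0$ be as in Theorem \ref{thm1}. There are numbers $c_j\ge2^{-j}$ with $c_{j+1}\sim c_j$ and $\sum c_j^2\ls1$, and for large $j$ there are smooth pairs $U_0^j=(r^j_0,u_0^j)$ on $\Omega^{(j)}$, converging to $U_0$, such that
\[
[U_0^{j+1}-U_0^j]_k\ls\la^{-s}c_j\quad(k\ge0),\qquad [U_0^j]_k\ls\la^{-s}c_j\quad(k\ge N_0),
\]
and $A(U_0^j)+\|\curl u_0^j\|_{C^\theta}\ls1$. The constants depend on $k$ and $M$.
\end{lemma}

\begin{proof}
Choose a smooth function $\tilde\ell\sim\ell$ with $|\nabla^k\tilde\ell|\ls\ell m^{-k}$. Take a partition of unity $\chi_i$ subordinate to a fine cover, with a unit vector $\nu_i$ in each chart, which points into $\Omega_0$ in the boundary charts. Let $\varphi_i\in C_c^\infty$ be supported in the unit ball centered at $C\nu_i$, with integral one and vanishing moments of orders $1,\dots,N_0$. With $\Phi_y(x)=x+\tilde\ell(x)y$, define $U_0^j=R_jU_0$ by
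\[
r_0^j=\sum_i\chi_i\int\varphi_i(y)\,r_0\circ\Phi_y\,dy,\qquad
u_0^j=\sum_i\chi_i\int\varphi_i(y)\,(D\Phi_y)^T(u_0\circ\Phi_y)\,dy .
\]
Both operators reproduce polynomials of degree less than $N_0$, and $k$ derivatives of their kernels are $O(\ell^{-3-k})$. If $C$ is large, the points used by $R_j$ and $R_{j+1}$ within $\ell(x)$ of $x$ lie in a convex subset of $\Omega_0$ of size $\sim\ell$ on which $d\sim m$. Approximating by a polynomial on this set and integrating in $x$, we find
\[
[(R_{j+1}-R_j)V]_k\ls\min\big(|V|_0,\ \la^{-N_0}|V|_{N_0}\big).
\]
The same bound holds for $[R_jV]_k$ when $k\ge N_0$. We apply it to a decomposition \eqref{dec} of $U_0$ and obtain the first two estimates with
\begin{equation}\label{env}
c_j=2^{-j}+\sum_k2^{-|j-k|}a_k .
\end{equation}
The bound on $A$ follows from \eqref{emb2} by summing the differences.

The formula for $u_0^j$ averages pullbacks of the one-form $u_0$. Hence $\curl u_0^j$ consists of the same averages of pullbacks of the two-form $du_0$, and of terms $\nabla\chi_i\times(\text{an average of }u_0)$. Each average reproduces constants and has a kernel as above. Applied to $f\in C^\theta$, it differs from the nearby values of $f$ by $O(\ell^\theta)$ and has gradient $O(\ell^{\theta-1})$. It is therefore bounded in $C^\theta$.
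\end{proof}

By \eqref{emb2}, $|r_0^j-r_0|\ls\la^{-2-\sigma}$ on $\Omega_0$, and $\nabla r_0^j\to\nabla r_0$ uniformly. So for large $j$ the restriction of $U_0^j$ to $\{r_0^j>0\}$ is a smooth $2\delta_0$-close state. Its boundary lies within $O(\la^{-2-\sigma})$ of $\partial\Omega_0$, and $\|U_0^j\|_N\ls\la^{N-s}c_j$ for $N\ge N_0$.

\section{A Priori Estimates}\label{sec:apriori}

In this section $3/4<\sigma\le1$. We put $\delta=\frac12(\sigma-\frac34)$, so that $\theta<\delta/4$. For $j_0\le j\le j_1$ let $U^j=(r^j,u^j)$ be the smooth solution with data $U_0^j$, and let $\Omega_t^j$ be its domain. Write
\[
\la=2^j,\qquad b_j=\|r^j\|_{C^{1,1/2}}+\|u^j\|_{C^{1,\theta}},\qquad V^j=(q^j,w^j)=U^{j+1}-U^j\quad(j<j_1),
\]
where the solutions are extended as explained below. We make the following a priori assumptions on an interval $[0,T_*]$ with $T_*\le1$:
\begin{enumerate}
\item[(H1)] $U^j(t)$ is $4\delta_0$-close and $A(U^j(t))\le M_1$;
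\item[(H2)] $\int_0^{T_*}b_j\,dt\le1$;
\item[(H3)] the Hausdorff distance between $\partial\Omega^j_t$ and $\partial\Omega^{j+1}_t$ is at most $\la^{-8/3}$;
\item[(H4)] $\int_0^{T_*}\la\|\nabla q^j\|_{L^\infty(\Omega^j_t)}\,dt\le1$.
\end{enumerate}
Here $M_1$ is four times the bound for $A(U_0^j)$ in Lemma \ref{reg}, and $j_0$ is large. Implicit constants may depend on $s,\theta,M$ and on the number of derivatives, but not on $j,j_0,j_1,T_*$.

\begin{proposition}\label{prop}
There are $j_0$ and $T>0$, depending only on $s,\theta,M$, with the following property. If (H1)--(H4) hold and $T_*\le T$, then they hold with $3\delta_0$ in place of $4\delta_0$ and with all right-hand sides halved.
\end{proposition}

We first extend the solutions. Proposition \ref{IT}(ii) and \eqref{emb1} with $i=N_0$ give
\begin{equation}\label{high}
[U^j]_k\ls\la^{-s}c_j\qquad(k\ge N_0).
\end{equation}
Combining this with (H1), \eqref{emb2} and \eqref{landau}, we get
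\begin{equation}\label{crude}
\ell^k|\nabla^kr^j|\ls\ell^{5/4}\quad(k\ge2),\qquad \ell^k|\nabla^ku^j|\ls\ell^{3/4}\quad(k\ge1).
\end{equation}
By \eqref{crude} and the equations, in the variables $(\la^2t,\la^2x)$ the functions $\la^2r^j$ and $u^j$ have bounded derivatives of all orders within unit distance of the boundary. In these variables the boundary is therefore uniformly smooth. At each time we extend $U^j$ along the normal lines by Seeley's operator \cite{Se}. The extension is defined up to distance $c\la^{-2}$, and its space-time derivatives of order $k$ are $O(\la^{2k})$.

We use the extension only up to distance $O(\la^{-5/2})$. There, Taylor's formula of order $k'$ at the nearest boundary point has a remainder that gains the factor $\la^{-k'/2}$. Call a function \emph{negligible} if it and each of its derivatives is $O(\la^{-k})$ for every $k$. It follows that the extension solves \eqref{E} up to negligible errors, and that at $t=0$ it agrees with $U_0^j$ up to a negligible error. It also follows that bounds such as \eqref{high} and \eqref{crude}, which hold for all sufficiently high derivatives, remain true for the extension. Let $\hat\Omega^j_t$ be the $\la^{-5/2}$-neighborhood of $\Omega^j_t$. By (H3), it contains $\Omega^k_t$ for all $k\ge j$, and $V^j$ is defined on it.

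Proposition \ref{prop} rests on three lemmas. Set
\[
z^j=w^j\cdot\nabla r^j+\kappa r^j\dv w^j,\qquad \beta_j(t)=\la\|\nabla q^j\|_{L^\infty(\Omega^j_t)}+\|\nabla z^j\|_{L^\infty(\Omega^j_t)} .
\]

\begin{lemma}\label{diff}
On $\hat\Omega^j_t$ we have $[V^j]_k\ls\la^{-s}c_j$ for all $k\ge0$. In particular,
\begin{equation}\label{point}
\ell^k\big(\la|\nabla^kq^j|+n|\nabla^kw^j|+|\nabla^kz^j|\big)\ls\la^{-1-\sigma}n^{-\al-\frac12}.
\end{equation}
\end{lemma}

This gives only $\beta_j\ls\la^{1-\sigma}$. The next lemma gains almost a quarter of a derivative.

\begin{lemma}\label{disp}
$\|\beta_j\|_{L^2(0,T_*)}\ls\la^{-\delta}$.
\end{lemma}

\begin{lemma}\label{sch}
Let $(r,u)$ be a smooth $4\delta_0$-close state with $\|r\|_{C^{1,1/4}}\le M_1$, and let $0<\theta<1/4$. Suppose that for each $x_0\in\Omega$ there is an affine function $P$ with
\begin{equation}\label{camp}
\big|(u-u(x_0))\cdot\nabla r+\kappa r\dv u-P\big|\le\mathcal K|x-x_0|^{1+\theta}\quad\text{in }\Omega .
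\end{equation}
Then $\|u\|_{C^{1,\theta}}\ls\|u\|_{L^\infty}+\|\curl u\|_{C^\theta}+\mathcal K$.
\end{lemma}

\subsection{The proof of Lemma \ref{diff}: Energy estimates for the differences}

We drop the index $j$ and write $\tilde u=u^{j+1}$. Subtracting the equations gives
\begin{equation}\label{deq}
D_tq+z=f,\qquad D_tw+\nabla q=g,
\end{equation}
where, up to negligible errors, $f=-\kappa q\dv\tilde u-w\cdot\nabla q$ and $g=-w\cdot\nabla\tilde u$. By \eqref{emb1}, and \eqref{high} for $j$ and $j+1$,
\begin{equation}\label{Vk}
[V]_k\ls|V|_0+\la^{-s}c_j\qquad(k\ge0).
\end{equation}
By \eqref{crude}, $|\nabla^2\tilde u|\ls\la^{5/2}$, so $|\nabla\tilde u|\ls1+b_{j+1}$ on $\Omega^j_t$. Also $\|d^{(\al-1)/2}w\|_{L^2}\ls\la[V]_0$. Hence
\begin{equation}\label{force}
|(f,g)|_0\ls\mathfrak b\,(|V|_0+\la^{-s}c_j),\qquad \mathfrak b=1+b_j+b_{j+1}+\la\|\nabla q\|_{L^\infty},
\end{equation}
and $\int_0^{T_*}\mathfrak b\,dt\le4$.

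Let $E=\int_{\Omega_t^j}r^{\al-1}(q^2+\kappa r|w|^2)\,dx\sim|V|_0^2$. Since $r^{\al-1}z=\kappa\dv(r^\al w)$, the terms $z$ and $\nabla q$ cancel when we differentiate $E$. Since $|D_tr|\ls b_jr$, we obtain
\[
\frac{dE}{dt}\ls b_jE+E^{1/2}|(f,g)|_0 .
\]
Gronwall's inequality and Lemma \ref{reg} give $|V|_0\ls\la^{-s}c_j$. The lemma follows from \eqref{Vk}, Taylor's formula, \eqref{emb2} and \eqref{crude}. \qed

\subsection{The proof of Lemma \ref{disp}: Dispersive estimates}

\emph{Step 1: the model system.} On the half-space $\{y=(y',y_3):y_3>0\}$, with a constant $a\sim1$, consider
\begin{equation}\label{model}
\partial_tS+\cD W=G_1,\qquad\partial_tW+\nabla S=G_2,\qquad \cD W=a(W_3+\kappa y_3\dv W).
\end{equation}
Fix a smooth function $\psi$ of integral one, supported in the ball of radius $1/2$. For $\mu\ge1$, an integer $k\ge1$ and $\bar y\in\R^2$, let $\psi_{k,\bar y}$ be its $L^1$-normalized dilate by the factor $k\mu^{-2}$, centered at $(\bar y,k^2\mu^{-2})$.

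\begin{lemma}\label{half}
Let $(S,W)$ be a smooth solution of \eqref{model} with bounded support, on an interval $I\ni t_0$ with $|I|\le1$. Let $\mathcal N=|(S,W)(t_0)|_0+\int_I|(G_1,G_2)|_0\,dt$, and
\[
\Gamma_k(t)=\sup_{\bar y}\Big(\mu\Big|\int S\,\nabla\psi_{k,\bar y}\,dy\Big|+\Big|\int\cD W\,\nabla\psi_{k,\bar y}\,dy\Big|\Big).
\]
Then $\|\Gamma_k\|_{L^2(I)}\ls_\eta\mu^{\al+\frac92+\eta}k^{-\al-\frac12}\mathcal N$ for every small $\eta>0$.
\end{lemma}

\begin{proof}
Let $\mathcal L=-\cD\nabla=-\kappa a(y_3\Delta+\al\partial_3)$. After a Fourier transform in $y'$, it has in $L^2(y_3^{\al-1}dy_3)$ the orthogonal eigenbasis and the eigenvalues
\[
e^{-|\xi|y_3}L_p^{(\al-1)}(2|\xi|y_3),\qquad\tau_p^2=\kappa a(2p+\al)|\xi|,\qquad p=0,1,2,\dots,
\]
where $L_p^{(\al-1)}$ are the Laguerre polynomials. Denote by $f_p(\xi)$ the coefficients of $f$ in the normalized basis. Then
\[
(\partial_t\mp i\tau_p)\big(S_p\pm i\tau_p^{-1}(\cD W)_p\big)=(G_1)_p\pm i\tau_p^{-1}(\cD G_2)_p .
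\]
We have $\int y_3^{\al-1}\varphi\,\cD W=-\kappa a\int y_3^\al W\cdot\nabla\varphi$, so Bessel's inequality gives
\[
\sum_p\|\tau_p^{-1}(\cD W)_p\|_{L^2_\xi}^2\ls\int y_3^\al|W|^2 .
\]
Let $\mathcal N_{p,\zeta}$ be the $L^2$ norm of the data plus the $L^1_tL^2$ norm of the forcing in the $p$-th pair of equations, restricted to the dyadic shell $|\xi|\sim\zeta$. By Minkowski's inequality, $\sum\mathcal N_{p,\zeta}^2\ls\mathcal N^2$.

On this shell $\tau_p\sim\nu:=((p+1)\zeta)^{1/2}$. The Hessian of $|\xi|^{1/2}$ on $\R^2$ is nondegenerate. By stationary phase, the kernel of $e^{it\tau_p(D)}$ localized to the shell is $O(\zeta^2(1+\nu|t|)^{-1})$. By the $TT^*$ argument and Young's inequality, this operator maps $L^2$ to $L^2(I;L^\infty)$ with norm
\[
\ls\zeta\nu^{-\frac12+\eta}=(p+1)^{-1}\nu^{\frac32+\eta}.
\]

The integrals in $\Gamma_k$ are the pairings in $L^2(y_3^{\al-1}dy)$ with horizontal translates of $\varphi=y_3^{1-\al}\nabla\psi_{k,0}$. On the support of $\varphi$, each application of $\mathcal L$ costs $O(\mu^2)$. Thus, for $h=0,2$,
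\[
\int_{\R^2}\|\mathcal L^h\varphi(y',\cdot)\|_{L^2(y_3^{\al-1}dy_3)}\,dy'\ls\mu^{2h}\Phi,\qquad\Phi=\mu^{\al+2}k^{-\al-\frac12}.
\]
Hence $|\varphi_p(\xi)|\ls\Phi(1+\nu/\mu)^{-4}$ on the shell. Duhamel's formula now gives
\[
\|\Gamma_k\|_{L^2(I)}\ls\Phi\sum_{p,\zeta}\frac{(\mu+\nu)\,\nu^{\frac32+\eta}}{(p+1)(1+\nu/\mu)^4}\,\mathcal N_{p,\zeta}\ls\Phi\mu^{\frac52+\eta}\mathcal N,
\]
where the last step is the Cauchy--Schwarz inequality.
\end{proof}

\emph{Step 2: reduction to the model.} Divide $[0,T_*]$ into $O(\la^{1/2})$ intervals $I$ with $\int_I\mathfrak b\,dt\le\la^{-1/2}$. In particular $|I|\le\la^{-1/2}$. In each $I$ choose $t_0$ with $|I|\,b_j(t_0)\le\la^{-1/2}$. Cover $\partial\Omega^j_{t_0}$ by balls of radius $R=\la^{-1}$, centered on it, with bounded overlap.

For each ball, choose orthonormal coordinates with origin at its center and $\nabla r(t_0,0)=ae_3$. Label the nearby particles at time $t_0$ by $y=(x_1,x_2,r(t_0,x)/a)$, and let $Y(t,y)$ be their positions at time $t$. We claim that for $t\in I$ and $|y|\le20R$,
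\begin{equation}\label{frozen}
|DY-\mathrm{Id}|+\Big|\frac{r(t,Y)}{ay_3}-1\Big|+|\nabla r(t,Y)-ae_3|\ls e(t),
\end{equation}
where
\[
e(t)=\min\big\{\la^{-1/4},\ \la^{-1/2}(1+b_j(t_0)+b_j(t))\big\}.
\]
Indeed, at a fixed time $\nabla r$ oscillates by $O(\min\{R^{1/4},b_jR^{1/2}\})$ on a set of size $R$. Along a particle path, $DY$ and $\log r$ change by $O(\int_Ib_j)$. So does $\nabla r$ along the boundary path $y=0$, because $D_t\nabla r=-(\nabla u)^T\nabla r-\kappa(\dv u)\nabla r$ there. This proves \eqref{frozen}. Note that $\int_Ie\,dt\ls\la^{-1}$.

Let $\chi(y)$ be a cutoff at scale $R$, equal to $1$ for $|y|\le10R$ and supported in $|y|\le20R$. Put $(S,W)=\chi\cdot(q,w)\circ Y$. By \eqref{frozen}, with the functions on the right evaluated at $Y$,
\begin{equation}\label{compare}
\begin{split}
\cD W&=\chi z+O\big(e\,(|w|+d|\nabla w|)\big)+O(y_3|\nabla\chi||w|),\\
\nabla S&=\chi\nabla q+O(e|\nabla q|)+O(|\nabla\chi||q|).
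\end{split}
\end{equation}
Since $\partial_t(q\circ Y)=(D_tq)\circ Y$, and likewise for $w$, \eqref{deq} shows that $(S,W)$ solves \eqref{model}. The forcing consists of $\chi\cdot(f,g)\circ Y$ and the errors in \eqref{compare}. In the norm $|\cdot|_0$, the errors containing $e$ are $O(e\la([V]_0+[V]_1))$. Since $y_3\ls R$, those containing $\nabla\chi$ are $O(R^{-1/2}|V|_0)$. The patches have bounded overlap, so \eqref{force} and Lemma \ref{diff} give
\[
\Big(\sum_{\rm patches}|(G_1,G_2)|_0^2\Big)^{1/2}\ls(\mathfrak b+\la e+\la^{1/2})\la^{-s}.
\]
The integral of the right side over $I$ is $O(\la^{-s})$. Hence $\sum_{\rm patches}\mathcal N^2\ls\la^{-2s}$.

We apply Lemma \ref{half} with $\mu=\la^{1+\eta}$, and let $\Gamma(t)$ be the supremum of $\Gamma_k(t)$ over all $k$ and all patches. Since $\sum_kk^{-2\al-1}<\infty$, we get $\int_I\Gamma^2dt\ls\la^{1-2\sigma+C\eta}$. Summing over the intervals yields
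\begin{equation}\label{Gamma}
\|\Gamma\|_{L^2(0,T_*)}\ls\la^{\frac34-\sigma+C\eta}.
\end{equation}

\emph{Step 3: pointwise bounds.} If $d(x)\ge R$, then $n\ge\la^{1/2}$, and \eqref{point} gives $\la|\nabla q|+|\nabla z|\ls\la^{1/4-\sigma}$.

If $d(x)<R$, then $x=Y(t,y)$ with $|y|\le5R$ in some patch. Some $\psi_{k,\bar y}$ is supported within distance $O(\la^{-\eta}\ell(x))$ of $y$, in the region where $\chi=1$. We apply \eqref{landau} to $\nabla q$ and $\nabla z$ with $\varrho=\la^{-\eta/2}\ell$ and $k'$ large. By \eqref{point},
\[
\ell\,(\la|\nabla^2q|+|\nabla^2z|)\ls\la^{\eta/2}\beta_j+\la^{-1}.
\]
Together with $DY=\mathrm{Id}+O(\la^{-1/4})$, this shows that $\la\nabla q(x)$ and $\nabla z(x)$ differ from the $\psi_{k,\bar y}$-averages of $\la\nabla(q\circ Y)$ and $\nabla(z\circ Y)$ by $O(\la^{-\eta/2}\beta_j+\la^{-1})$. We integrate by parts in these averages. By \eqref{compare} and \eqref{point}, $z\circ Y=\cD W+O(\la^{-5/4-\sigma})$ on the support, while $\|\nabla\psi_{k,\bar y}\|_{L^1}\ls\mu^2$. Altogether,
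\[
\beta_j\ls\Gamma+\la^{-\eta/2}\beta_j+\la^{\frac34-\sigma+2\eta}.
\]
We fix $\eta$ small compared to $\delta$. For large $j_0$ the middle term is absorbed, and \eqref{Gamma} proves Lemma \ref{disp}. \qed

\subsection{The proof of Lemma \ref{sch}: Elliptic estimates}

We use the scaling method of Simon \cite{Si}. If the lemma fails, there are states $(r_i,u_i)$ for which the $C^\theta$ seminorm of $\nabla u_i$ is $1$ while the right-hand side tends to $0$. By interpolation, $\|\nabla u_i\|_{L^\infty}\to0$. Choose $x_i,x_i'$ with $|\nabla u_i(x_i)-\nabla u_i(x_i')|\ge\frac12\varrho_i^\theta$, where $\varrho_i=|x_i-x_i'|$. Then $\varrho_i\to0$. Put
\[
v_i(y)=\varrho_i^{-1-\theta}\big(u_i(x_i+\varrho_iy)-u_i(x_i)-\varrho_i\nabla u_i(x_i)y\big),\qquad\tilde r_i(y)=\varrho_i^{-1}r_i(x_i+\varrho_iy).
\]
The linear part of $u_i$ at $x_i$ contributes to \eqref{camp} an affine function plus $o(|x-x_i|^{5/4})$. Hence there are affine functions $P_i$ with
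\begin{equation}\label{blow}
v_i\cdot\nabla\tilde r_i+\kappa\tilde r_i\dv v_i-P_i\to0
\end{equation}
locally uniformly. A subsequence of $v_i$ converges locally in $C^1$ to a field $v$ that is not affine, has $\curl v=0$, and satisfies $|v|\ls|y|^{1+\theta}$.

Suppose first that $\tilde r_i(0)\to\infty$. Then $v$ is defined on $\R^3$. Dividing \eqref{blow} by $\tilde r_i(0)$ shows that $\dv v$ is affine, hence constant by the growth of $\nabla v$. So $v$ is harmonic, and therefore affine. This is a contradiction.

Otherwise, after a rigid motion, the limit domain is $\{y_3>0\}$. There $v=\nabla\phi$, where $\phi$ is $C^2$ up to the boundary and $y_3\Delta\phi+\al\partial_3\phi$ is affine. Mollify $\phi$ in $y'$. Its horizontal derivatives $\phi'$ of order at least two solve $\dv(y_3^\al\nabla\phi')=0$, and Caccioppoli's inequality holds for them with no boundary term. Iterating it, we see that the horizontal derivatives of order $k$ satisfy
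\[
\int_{|y|<R}y_3^\al|\phi'|^2\ls R^{\al+7+2\theta-2k}\qquad(R\ge1).
\]
They vanish for large $k$, so $\phi$ is a polynomial in $y'$. Its coefficients $c(y_3)$ are $C^2$ up to $0$. Starting from the top degree, they solve equations $y_3c''+\al c'=\text{polynomial}$. Such an equation has a polynomial solution, and the nonconstant homogeneous solutions have unbounded derivative $Cy_3^{-\al}$. Hence $\phi$ is a polynomial. By its growth, its degree is at most two. So $v$ is affine, again a contradiction. \qed

\subsection{The proof of Proposition \ref{prop}}

We write $C(j_0)$ for constants that also depend on $j_0$. Fix $k$ with $j_0\le k\le j_1$. On $\Omega^k_t$ we have $U^k=U^{j_0}+\sum_{j_0\le j<k}V^j$, and the space-time $C^3$ norm of $U^{j_0}$ is at most $C(j_0)$.

By \eqref{point}, $|q^j|\ls\la^{-2-\sigma}$ on $\hat\Omega^j_t$. On this set $|r^j|$ and $|r^{j+1}|$ are comparable to the distances to their zero sets. Since $2+\sigma>8/3$, this improves (H3). Lemma \ref{disp} improves (H4). Next, \eqref{point} gives $\sum_jA(V^j)\ls2^{j_0(1/2-\sigma)}$. Also $U^{j_0}(t)$ differs from $U_0^{j_0}$ in $C^2$ by $C(j_0)T$ plus a negligible error. So (H1) improves if we choose $j_0$ large and then $T$ small.

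It remains to improve (H2). Since $\Omega^k_t\subset\hat\Omega^j_t$, the mean value theorem and \eqref{point} give $\la|\nabla q^j|+|\nabla z^j|\ls\beta_j+\la^{-1/4}$ on $\Omega^k_t$. We use \eqref{landau} with $\varrho=\la^{-2-\delta/4}$ and interpolate. As $2\theta<\delta/2$, we find on $\Omega^k_t$
\begin{equation}\label{holder}
\|q^j\|_{C^{1,1/2}}+\|z^j\|_{C^{1,\theta}}\ls\la^{3\delta/4}(\beta_j+\la^{-1/4})=:\tilde\beta_j .
\end{equation}

We now verify \eqref{camp} for $U^k$. Fix $x_0$ and put $u_\circ=u^k(x_0)$. By \eqref{E},
\[
(u^k-u_\circ)\cdot\nabla r^k+\kappa r^k\dv u^k=-(\partial_t+u_\circ\cdot\nabla)\Big(r^{j_0}+\sum_jq^j\Big).
\]
By \eqref{deq},
\[
(\partial_t+u_\circ\cdot\nabla)q^j=-z^j+f+(u_\circ-u^j(x_0))\cdot\nabla q^j-(u^j-u^j(x_0))\cdot\nabla q^j .
\]
From \eqref{crude} and \eqref{point} we get $\|f\|_{C^{1,\theta}}\ls\la^{1/2-\sigma+2\theta}$. Since $|u_\circ-u^j(x_0)|\ls\la^{-1-\sigma}$, the third term is $O(\la^{1-2\sigma+2\theta})$ in $C^{1,\theta}$. In the last term, the first factor vanishes at $x_0$ and is $O(\la^{1/2+2\theta})$ in $C^{1,\theta}$, while the second is $O(\la^{2\theta-\sigma})$ in $C^\theta$. So this term is an affine function plus $O(\la^{1/2-\sigma+4\theta}|x-x_0|^{1+\theta})$. All three powers of $\la$ are at most $\la^{-1/4}$. Hence \eqref{camp} holds with $\mathcal K\ls C(j_0)+\sum_j\tilde\beta_j$.

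By \eqref{transport}, (H2) and Lemma \ref{reg},
\begin{equation}\label{vort}
\|\curl u^k(t)\|_{C^\theta}\ls\|\curl u^k_0\|_{C^\theta}\exp\Big(C\int_0^tb_k\,dt'\Big)\ls1 .
\end{equation}
Lemma \ref{sch} and \eqref{holder} now give $b_k\ls C(j_0)+\sum_j\tilde\beta_j$. By Lemma \ref{disp},
\[
\int_0^{T_*}b_k\,dt\ls C(j_0)T+2^{-j_0\delta/4}.
\]
This is less than $1/2$ if $j_0$ is large and then $T$ is small. \qed

\section{Existence proof}\label{sec:exist}

We prove Theorem \ref{thm1}. For each $j_1$, the assumptions (H1)--(H4) hold for a short time. By Propositions \ref{prop} and \ref{IT}(ii) and a continuity argument, the solutions $U^j$ exist and satisfy them on $[0,T]$. Since $T$ does not depend on $j_1$, this is true for all $j\ge j_0$.

By (H3), the domains $\Omega^j_t$ converge to a domain $\Omega_t$, which lies in every $\hat\Omega^j_t$. On it we define
\[
U=U^{j_0}+\sum_{j\ge j_0}V^j .
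\]
By \eqref{point}, the series converges in $C^{1,1/4}\times C^{3/4}$ uniformly in $t$, and in $C^2$ on interior compact sets. So $U$ is a solution with initial value $U_0$. Lemmas \ref{diff} and \ref{emb} give, on $\Omega_t$,
\[
2^{js}|V^j|_0+2^{j(s-N_0)}\|V^j\|_{N_0}\ls c_j .
\]
By \eqref{dec}, $\|U(t)\|_s$ is bounded and
\begin{equation}\label{tail}
\sup_{[0,T]}\|U-U^k\|_{\cH^s(\Omega_t)}^2\ls\sum_{j\ge k}c_j^2 .
\end{equation}
The other bounds in the theorem follow from \eqref{vort}, (H2) and Fatou's lemma. Uniqueness is Proposition \ref{IT}(iii).

For continuity, let $t_i\to t$, and let $U_{0,i}\to U_0$ in $\bH^s$ within the set of data of the theorem. These data are uniformly approximated in $\cH^s$ by smooth pairs. So the sequences \eqref{env} can be chosen with uniformly small tails in $\ell^2$. Along a subsequence, each family $U_i^k$ converges in $C^\infty$ on a neighborhood of the limit domain. The solutions $U_i$ then converge to a solution with the same bounds and with initial value $U_0$. By uniqueness it is $U$. The estimate \eqref{tail} holds uniformly in $i$ and passes to the limit. Hence the smooth pairs $\lim_iU_i^k(t)$, for large $k$, show that $U_i(t_i)\to U(t)$ in $\bH^s$. Every subsequence has a further subsequence with this property, which completes the proof. \qed

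\section{Ill-posedness proof}\label{sec:ill}

We prove Theorem \ref{thm2} by contradiction. Suppose that every smooth $w_0$ with $\|(0,w_0)\|_s\le\varepsilon$ gives a solution on $[0,T]$ with $\|U\|_s\le M$. We call these solutions \emph{admissible}. Constants may now depend on $(r_0,u_0)$, $s$, $\varepsilon$ and $M$.

Take $r_*$ to be an extension of $r_0$. As long as an admissible solution is $4\delta_0$-close, \eqref{pieces} bounds $u$, $\partial_tr$ and a H\"older norm of $\nabla r$. By interpolation, for some $c>0$,
\begin{equation}\label{normal}
|\nabla r(t,x)-\nabla r_0(x')|\ls(t+|x-x'|)^c .
\end{equation}
After decreasing $T$, we may thus assume that all admissible solutions are $\delta_0$-close on $[0,T]$. We may also assume that the solution with data $(r_0,u_0)$ is smooth on $[0,T]$. We choose coordinates with $0\in\partial\Omega_0$ and $\nabla r_0(0)=ae_3$, $a>0$.

\subsection{Relative energy}

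We compare solutions by the relative energy method \cite{Da}, used for the physical vacuum in \cite{LXZ}. Let $(\bar r,\bar u)$ be smooth on $[0,T]\times\R^3$, with $(\bar r,\bar u)=(-1,0)$ for large $|x|$. Let $R_1,R_2$ be its residuals in the two equations \eqref{E}. Normalize $\rho=r^\al$ and $p(r)=r_+^{\al+1}/(\al+1)$, and set
\[
\Pi=\al p(r)-\bar r\rho+p(\bar r)\ge0,\qquad\cE=\int_{\R^3}\tfrac12\rho|u-\bar u|^2+\Pi\,dx .
\]
Note that $\Pi\sim r^{\al-1}(r-\bar r)^2$ where $r\sim\bar r$, and $\Pi\ge\rho|\bar r|$ where $\bar r<0$. Suppose that $R_1=0$ where $\bar r\ge0$, and let $v=u-\bar u$. Differentiating the terms of $\cE$ one by one, we obtain
\begin{equation}\label{rel}
\frac{d\cE}{dt}=-\int\rho\,v\cdot(v\cdot\nabla\bar u)-\kappa\int\Pi\dv\bar u-\int\rho\,(R_1+v\cdot R_2).
\end{equation}
There are no boundary terms, because $r$ is Lipschitz in $(t,x)$ and all the fluxes vanish with $\rho$.

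If $(\bar r,\bar u)$ extends a smooth solution, with $\bar r$ a defining function of its domain, then $|R_1|+|R_2|\ls\max(-\bar r,0)$. Hence $d\cE/dt\ls\cE$. In particular, an admissible solution agrees with the smooth solution with the same data as long as the latter exists.

\subsection{A bound on the deformation}

\begin{lemma}\label{defo}
Let $U$ be a smooth solution on $[0,t_1]\subset[0,T]$ with data $(r_0,u_0+w_0)$, where $\|(0,w_0)\|_s\le\varepsilon/2$. Then $F=DX$ and $J=\det F$ satisfy
\[
|F^{-1}|^{s-\frac12}\le CJ^{\kappa(\al+s)/2}\qquad\text{on }[0,t_1]\times\overline\Omega_0,
\]
with $C$ independent of $w_0$ and $t_1$.
\end{lemma}

\begin{proof}
By continuity it suffices to consider $x_0\in\Omega_0$. Let $x(t)=X(t,x_0)$, $r_t=r(t,x(t))$ and $\Sigma(t)=\nabla u(t,x(t))$, so that $\dot F=\Sigma F$. Take a divergence-free $W_0\in C_c^\infty$ with $\|W_0\|_{H^{N_0}}\le1$. Add to the initial velocity the field
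\[
a_\varrho W_0\Big(\frac{x-x_0}\varrho\Big),\qquad a_\varrho=c\,\varepsilon\,r_0(x_0)^{-\frac{\al+s}2}\varrho^{s-\frac32}.
\]
For small $\varrho$ this is a single piece in \eqref{dec}, with $2^k\sim r_0(x_0)^{1/2}/\varrho$. Its norm is at most $\varepsilon/2$ if $c$ is small, and $c$ does not depend on $x_0$. Let $U^\varrho$ be the corresponding admissible solution. Its relative energy with respect to $U$ is $O(a_\varrho^2\varrho^3)$, with a constant depending on $U$ and $x_0$. Since $U^\varrho$ is bounded in $H^s$ near $x(t)$ and $s>4$, it converges to $U$ in $C^1$ there.

The functions $(Q^\varrho,W^\varrho)(t,y)=a_\varrho^{-1}(U^\varrho-U)(t,x(t)+\varrho y)$ are therefore bounded in $L^\infty_tL^2$ on balls of radius $\sim1/\varrho$. With $u,r,u^\varrho,r^\varrho$ evaluated at $x(t)+\varrho y$, and $\mathcal T=\partial_t+\varrho^{-1}(u-\dot x)\cdot\nabla_y$, they satisfy
\[
\begin{split}
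\mathcal TW^\varrho+W^\varrho\cdot\nabla u^\varrho+\varrho^{-1}\nabla_yQ^\varrho&=0,\\
\varrho\,\big(\mathcal TQ^\varrho+W^\varrho\cdot\nabla r^\varrho+\kappa Q^\varrho\dv u^\varrho\big)+\kappa r\dv_yW^\varrho&=0 .
\end{split}
\]
We test the first equation against divergence-free fields and let $\varrho\to0$. Any weak limit $W\in L^\infty_tL^2(\R^3)$ solves
\[
\partial_tW+(\Sigma y)\cdot\nabla W+\Sigma W+\nabla P=0,\qquad\dv W=0,\qquad W(0)=W_0 .
\]
The Fourier transform solves this system explicitly: $\hat W(t,\xi(t))=J\,b(t)$, where
\[
\xi(t)=F^{-T}\xi_0,\qquad\dot b=-\Sigma b+2\,\frac{\xi\cdot\Sigma b}{|\xi|^2}\,\xi,\qquad b\perp\xi,\qquad b(0)=\hat W_0(\xi_0).
\]

Now fix $\zeta>0$. Using \eqref{dec}, split $U^\varrho(t)$ and $U(t)$ at the frequency $\zeta r_t^{1/2}/\varrho$. Near $x(t)$ the weights are comparable to powers of $r_t=r_0(x_0)J^{-\kappa}$. After rescaling, we get $W^\varrho=W_1+W_2$ with
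\[
\zeta^s\|W_1\|_{L^2}+\zeta^{s-N_0}\|\nabla^{N_0}W_2\|_{L^2}\le CJ^{\kappa(\al+s)/2},
\]
where $C$ does not depend on $U$ or $x_0$. In the limit,
\[
\|\hat W(t)\|_{L^2(|\xi|\sim\zeta)}\le C\zeta^{-s}J^{\kappa(\al+s)/2}.
\]
By linearity and density, this holds for all divergence-free $W_0$ in the unit ball of $H^{N_0}$. Letting $\hat W_0$ concentrate at a unit vector $\xi_0$, we obtain
\[
J^{1/2}|\xi(t)|^s|b(t)|\le CJ^{\kappa(\al+s)/2}|b(0)| .
\]
For two solutions $b_1,b_2$, the quantity $J\det(b_1,b_2,\xi)$ is constant, as one checks by differentiating. Starting from an orthonormal frame, one of them therefore has $|b(t)|\ge(J|\xi(t)|)^{-1/2}$. The lemma follows by maximizing over $\xi_0$.
\end{proof}

\subsection{The case $s<\al+5$}

We violate Lemma \ref{defo} with a long thin jet near the boundary. We choose in turn a large $L$, a large $\Lambda$ and a small $h$. Constants $C_L$ may depend on $L$, but not on $\Lambda$ or $h$.

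Let $\phi\in C_c^\infty(\{1<y_3<4\})$ be equal to $y_2y_3$ near $(0,0,2)$, and put
\[
v(y)=(\partial_2\phi,\,-\Lambda^{-1}\partial_1\phi,\,0)(y_1/\Lambda,y_2,y_3),\qquad w_0=\Lambda h\Big(\frac{ax_3}{r_0}\Big)^\al v\Big(\frac xh\Big).
\]
Then $\dv(r_0^\al w_0)=0$, $|\nabla v|\ls1$, $\|v\|_{L^2}\ls\Lambda^{1/2}$ and $\|v\cdot\nabla v\|_{L^2}\ls\Lambda^{-1/2}$. Moreover,
\[
\|(0,w_0)\|_s\ls\Lambda^{3/2}h^{(\al+5-s)/2}\to0\qquad\text{as }h\to0 .
\]

Let $\bar U=(\bar r,\bar u)$ be the extended solution with data $(r_0,u_0)$, and let $\bar X$ be its flow. Set $w=(D\bar X\,w_0)\circ\bar X^{-1}$. Then $\dv(\bar r^\al w)=0$ and $\partial_tw+\bar u\cdot\nabla w=w\cdot\nabla\bar u$. So in the gas the pair $(\bar r,\bar u+w)$ has the residuals
\[
R_1=0,\qquad R_2=2w\cdot\nabla\bar u+w\cdot\nabla w .
\]
In the variable $y=(x-\bar X(t,0))/h$, the field $w/(\Lambda h)$ converges in $C^\infty$ as $h\to0$ to $\bar Fv(\bar F^{-1}y)$, where $\bar F=D\bar X(t,0)=\mathrm{Id}+O(t)$. Hence, for small $h$,
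\[
|\nabla w|\ls\Lambda,\qquad\|\bar r^{\al/2}R_2\|_{L^2(\{\bar r>0\})}\ls\Lambda^{3/2}h^{(\al+5)/2}.
\]

Let $U$ be the smooth solution with data $(r_0,u_0+w_0)$. On an interval $[0,t]$ with $t\le L/\Lambda$, assume that
\begin{equation}\label{boot}
B(U)\le C_0\Lambda,\qquad A(U)\le\sup A(\bar U)+1,\qquad|r-\bar r|\le h^{5/4}\ \text{ on }\Omega_t,
\end{equation}
where $C_0$ is large and depends only on $\phi$ and $\bar U$. Then \eqref{rel} and Proposition \ref{IT}(ii) give
\[
\cE^{1/2}\le C_L\Lambda^{1/2}h^{(\al+5)/2},\qquad\|U\|_{N_0}\le C_L\Lambda^{3/2}h^{(\al+5-N_0)/2}.
\]
The second bound also holds for $(\bar r,\bar u+w)$ on $\Omega_t$. We apply Lemma \ref{emb} to $V=(r-\bar r,\,u-\bar u-w)$ with $\la=h^{-1/2}\Lambda^{1/N_0}$. On $\{d>c\la^{-2}\}$ we have $r\sim\bar r$, so $\cE^{1/2}$ controls $|V|_0$ there. Since $N_0\ge4(\al+5)$, we get $[V]_k\le C_L\Lambda^{3/4}\la^{-\al-5}$ for $k\le2$. Thus, for $k\le2$,
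\[
|\nabla^k(r-\bar r)|\le C_L\Lambda^{3/4}\la^{2k-3},\qquad|\nabla^k(u-\bar u-w)|\le C_L\Lambda^{3/4}\la^{2k-2}.
\]
For large $\Lambda$ and small $h$ this strictly improves \eqref{boot}. So $U$ is smooth on $[0,L/\Lambda]$ and obeys these bounds there.

In the variables $(\Lambda t,y)$, the particles therefore move with velocity $v+o(1)$ in $C^1(\{|y|\le3L\})$, as $h\to0$ and then $\Lambda\to\infty$. Near the segment from $(0,0,2)$ to $(2L,0,2)$ we have $v=y_3e_1$. So for the particle starting at $(0,0,2h)$,
\[
F(L/\Lambda)=\mathrm{Id}+L\,e_1\otimes e_3+o(1).
\]
Hence $J\to1$ and $|F^{-1}|\ge L/2$. For large $L$ this contradicts Lemma \ref{defo}.

\subsection{The case $s=\al+5$}

Let $\psi\in C_c^\infty$ be equal to $x_3e_1$ near $0$, and for a large integer $\mathsf n$ put
\[
w_0=\varepsilon'\mathsf n^{-1/2}\sum_{k=1}^{\mathsf n}4^{-k}\psi(4^kx).
\]
This is a decomposition \eqref{dec} with $a_k\ls\varepsilon'\mathsf n^{-1/2}$. So $\|(0,w_0)\|_s\le\varepsilon/2$ for a fixed small $\varepsilon'$. On the other hand, $\nabla w_0(0)=\varepsilon'\sqrt{\mathsf n}\,e_1\otimes e_3$.

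Let $U$ be the smooth solution with data $(r_0,u_0+w_0)$. While it exists it is admissible, so $\|U\|_s\le M$ and $A\ls1$. In a decomposition \eqref{dec} of $U$, the first $i$ pieces contribute $O(\sqrt i)$ to $B$, by \eqref{pieces}. By Lemma \ref{emb} with $\la=2^i$, the sum of the remaining pieces contributes $O(1+2^{-i}\|U\|_{N_0})$. Choosing $i$ suitably, we obtain an inequality of Brezis--Wainger type \cite{BW}:
\[
B\ls\sqrt{\mathcal Y},\qquad\mathcal Y=\log(2+\|U\|_{N_0}).
\]
Proposition \ref{IT}(ii) gives $\mathcal Y(t)\ls\mathsf n+\int_0^t\sqrt{\mathcal Y}\,dt'$. So $U$ is smooth on $[0,T]$, and $B\ls\sqrt{\mathsf n}$.

We follow the boundary particle starting at $0$. Along it, \eqref{transport} gives $\nabla r=J^{-\kappa}F^{-T}\nabla r_0$, and so $J^\kappa\ls|F^{-1}|$. Since $s-\frac12>\frac{\al+s}2$, Lemma \ref{defo} shows that $|F^{-1}|\ls1$. Therefore $J\ls1$, $|F|\ls J|F^{-1}|^2\ls1$, and $|\dot F|\ls\sqrt{\mathsf n}$.

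Let $X_1,X_2,X_3$ be the columns of $F$. Since $\ddot X=-\nabla r(t,X)$, the Cauchy invariants
\[
\omega_{ik}=\dot X_i\cdot X_k-\dot X_k\cdot X_i
\]
are constant in time. Thus $\omega_{31}=\varepsilon'\sqrt{\mathsf n}+O(1)$, while $\omega_{32}$ and $\omega_{12}$ are $O(1)$. The vectors $X_1,X_2$ are tangent to the boundary. Write $X_3=c^1X_1+c^2X_2+c^3\nu$, where $\nu=\nabla r/|\nabla r|$, and let $g_{ik}=X_i\cdot X_k$ for $i,k\in\{1,2\}$. Using $X_k\cdot\nu=0$, we compute
\[
\omega_{3k}=\sum_{i=1}^2\big(g_{ki}\dot c^i+c^i\omega_{ik}\big)+2c^3\,\dot\nu\cdot X_k\qquad(k=1,2).
\]
It follows that
\[
\dot c^1=g^{11}\varepsilon'\sqrt{\mathsf n}+O(1)+\Theta(F)\cdot\dot\nu,
\]
where $g^{11}\gtrsim1$ is an entry of $g^{-1}$, and $\Theta$ is a smooth function of the invertible matrix $F$. We integrate over $[0,t]$ and integrate by parts in the last term. By \eqref{normal}, $|\nu-e_3|\ls t^c$. Since $c^1$ is bounded, we arrive at
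\[
\varepsilon't\sqrt{\mathsf n}\ls1+t^{1+c}\sqrt{\mathsf n}.
\]
This is false for a small fixed $t$ and large $\mathsf n$. The proof of Theorem \ref{thm2} is complete. \qed

\section{Discussion}\label{sec:disc}

Two different mechanisms limit the regularity at a physical vacuum. Vorticity is carried by the particles and does not disperse, and Theorem \ref{thm2} shows that it forces $s>\al+5$. Sound waves do disperse along the boundary, and Theorem \ref{thm1} shows that they force no such restriction.

We have not determined the optimal exponent for irrotational data, or for data with H\"older vorticity. The gallery modes of \cite{A1,A2} indicate that $L^2_tL^\infty_x$ estimates cannot reach below $s=\al+9/2$, and this is the exponent in Lemma \ref{half}. The remaining quarter of a derivative is lost in the summation over time intervals in \eqref{Gamma}. Recovering it would require dispersive estimates on longer intervals, where the coefficients can no longer be frozen. We also do not know whether H\"older continuity of the vorticity can be weakened to continuity or boundedness.

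\end{document}
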